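# Distributed Brooks' Theorem in Θ(log\* n) Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $n$-node graph with maximum degree $\Delta\ge(\log n)^{1+1/\log^* n}$ and no $(\Delta+1)$-clique can be $\Delta$-colored in $O(\log^* n)$ rounds of the CONGEST model, with high probability. Fischer, Halldórsson and Maus [SODA '23] obtained this runtime for $\Delta=\omega(\log^{21}n)$. Even for $(\Delta+1)$-coloring, it was known only for $\Delta\ge\log^{2+\Omega(1)}n$.

We also prove that the runtime is optimal. For all $\log n\le\Delta\le n^{1-1/\log^* n}$, coloring with $O(\Delta)$ colors requires $\Omega(\log^* n)$ rounds, even in the LOCAL model. Constant-round algorithms had not been ruled out for any degree in this range.

## 1 Introduction

A coloring of a graph gives each node a color different from those of its neighbors. In the distributed version of the problem, the graph is also the network. Its $n$ nodes have identifiers from $\{1,\dots,n^3\}$, know $n$ and the maximum degree $\Delta$, and talk to their neighbors in synchronous rounds. Messages are unrestricted in the LOCAL model and have $O(\log n)$ bits in the CONGEST model. Local computation is free.

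Brooks' theorem [Bro41] says that for $\Delta\ge3$, a graph without a $(\Delta+1)$-clique is $\Delta$-colorable. Finding such a coloring takes $\Omega(\log_\Delta\log n)$ randomized rounds [BFH+16], but this bound is trivial for large degrees. Indeed, the main theorem of Fischer, Halldórsson and Maus [FHM23] gives a CONGEST algorithm that takes $\operatorname{poly}\log\log n$ rounds for $\Delta=\omega(\log^3n)$, and $O(\log^*n)$ rounds for $\Delta=\omega(\log^{21}n)$.

This leaves two questions. How large must $\Delta$ be for $O(\log^*n)$ rounds to suffice? And can large-degree graphs be colored faster still? The second question is raised in [FHM23] and, for $O(\Delta)$ colors, in [Mau21].

### 1.1 Results

Our first result lowers the exponent $21$ to $1+o(1)$. Let
$$T=\log^*n+\frac{\log\log n}{\log(\Delta/\log n)}.$$

**Theorem 1.1.** *There are a constant $c_0$ and a randomized $O(T)$-round CONGEST algorithm that w.h.p. $\Delta$-colors every graph with $\Delta\ge c_0\log n$ and no $(\Delta+1)$-clique. The runtime is always $O(\log\log n)$, and it is $O(\log^*n)$ if $\Delta\ge(\log n)^{1+1/\log^*n}$.*

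This is the threshold at which Schneider and Wattenhofer [SW10] reach $O(\log^*n)$ rounds with $O(\Delta)$ colors. Our second result shows that the runtime cannot be improved. We write $\log^{(i)}$ for the $i$-fold iterated logarithm.

**Theorem 1.2.** *Let $n$ be sufficiently large, $\log n\le\Delta\le n^{1-1/\log^*n}$, and $r\le(\log^*n)/20$. Suppose an $r$-round randomized LOCAL algorithm colors every $n$-node graph with maximum degree $\Delta$ and no $(\Delta+1)$-clique, with probability at least $1-1/n$. Then its palette has more than $\Delta\log^{(4r+10)}\Delta$ colors.*

Theorem 1.1 also yields $(\Delta+1)$-colorings, since the nodes can pretend that the graph has an extra component that is a star with $\Delta+1$ leaves. We thus obtain the following.

**Corollary 1.3.** *For $(\log n)^{1+1/\log^*n}\le\Delta\le n^{1-1/\log^*n}$, the randomized complexity of both $\Delta$-coloring and $(\Delta+1)$-coloring is $\Theta(\log^*n)$, in LOCAL and in CONGEST.*

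We do not prove that the degree threshold of Theorem 1.1 is optimal. The bound of [BFH+16] excludes $O(\log^*n)$ rounds only for $\Delta=(\log n)^{o(1/\log^*n)}$.

### 1.2 The Challenges

**Logarithmic degrees.** Consider a clique whose nodes have about $f$ outside neighbors each. Fast $(\Delta+1)$-coloring algorithms give these nodes spare colors in two ways. A random color trial creates about $f$ of them. Postponing nodes that have no postponed neighbors in other cliques creates about $\Delta/f$. One of these numbers must exceed $\log n$, so the case $f=\sqrt\Delta$ forces $\Delta\ge\log^2n$.

We instead finish each clique by *swaps*: an uncolored node takes the color of a *donor*, and the donor moves to a color unused in the clique. There are $\Theta(\Delta)$ donors and at least $f$ unused colors. This lets every clique test $\Omega(\Delta)$ swaps at once, whatever $f$ is.

Swaps require that the unused colors are not all blocked from outside. If a few outside nodes carry most of the edges into the clique, their random choices cannot guarantee this with high probability. We therefore join such nodes by *virtual edges*, which force them to spread over many colors.

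**The lower bound.** Round elimination turns an algorithm for one problem into a faster algorithm for a relaxed problem. In the usual randomized analysis, the error grows by factors that depend on $\Delta$. We need a bound on its growth that is essentially independent of $\Delta$.

In our relaxed problem, a node claims a set of about $k$ colors and has a budget slightly below $k^2$ for overlaps with its neighbors. The budget makes large claims rare, so a typical node has only a few relevant colors. A minimax argument on these colors then removes one round and preserves the form of the budget.

### 1.3 Related Work

For general degrees, $\Delta$-coloring takes $\tilde O(\log^{5/3}\log n)$ randomized LOCAL rounds [BBN25] and $\operatorname{poly}\log\log n$ CONGEST rounds [HM24]. Both papers rely on [FHM23] for $\Delta=\omega(\log^{21}n)$. Colorings with slightly fewer than $\Delta$ colors can be found in $O(\log^*n)$ LOCAL rounds when $\Delta\ge\log^{50}n$ [FHJM26]. For $(\Delta+1)$-coloring, the best earlier threshold that we know of is $\log^{2+\delta}n$, for any constant $\delta>0$ [HNT21].

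Our algorithm uses several known ideas:

- multi-color trials [SW10], same-colored non-edges [ACK19], and synchronized color trials [HKNT22];
- short random seeds [New91, HN23];
- swaps inside cliques, which go back to Molloy and Reed [MR14] and have distributed versions in [FGH+24, FHN24, FHJM26].

The papers [MR14, FHJM26] also control how many nodes of a clique each color blocks. Our enlarged almost-cliques follow [FHM23], and our heavy units resemble its special nodes. What we add are the virtual edges and a swap phase that works at logarithmic degree.

The $\Omega(\log^*n)$ bounds of Linial [Lin92] and Naor [Nao91] concern cycles. The result closest to Theorem 1.2 is by Balliu et al. [BBA+26]. They prove that randomized $O(\Delta)$-coloring takes $\Omega(\min\{\log\Delta/\log\log\Delta,\ \log_\Delta\log n\})$ rounds, which is a constant bound for $\Delta\ge\log n$. Two features of our proof also appear in theirs: nodes output color sets with exceptional ports, and each elimination step discards a layer of ports. The tower-spaced scales in Lemma 6.3 resemble those of the two-round algorithm in [KS25].

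### 1.4 Outline

Section 2 collects notation and tools. Section 3 describes the algorithm, and Section 4 analyzes it, apart from one lemma proved in Section 5. Section 6 contains the lower bound and can be read on its own.

## 2 Almost-Clique Decompositions & Tools

Let $[k]=\{1,\dots,k\}$ and $\log=\log_2$. We fix $\gamma=10^{-7}$ and $\kappa=\gamma/20$, then a sufficiently small constant $\varepsilon>0$, and finally a sufficiently large $c_0$. An event of probability $1-e^{-\Omega(\Delta)}$ then holds w.h.p. "Chernoff" refers to Lemma A.1.

The *palette* of a node consists of the colors in $[\Delta]$ not used by its neighbors. Its *slack* in a set $S$ is its palette size minus its number of uncolored neighbors in $S$. Coloring nodes of $S$ never decreases this slack. A node is *$\zeta$-sparse* if its neighborhood spans at most $\binom\Delta2-\zeta\Delta$ edges.

**Lemma 2.1** ([EPS15]; see [FHM23, Lemma 5.1]). *In a graph of maximum degree at most $\Delta$, let each node, with probability $1/20$, try a uniform color from $[\Delta]$ and keep it if no neighbor tries it. Then a $\zeta$-sparse node has slack $\Omega(\zeta)$ with probability $1-e^{-\Omega(\zeta)}$.*

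### 2.1 The Decomposition

**Lemma 2.2** ([HNT22]; see [FGH+23, Section 2.1]). *In $O(1)$ CONGEST rounds one can w.h.p. partition the nodes into a set of $\Omega(\varepsilon^2\Delta)$-sparse nodes and sets $C^\circ$ of size at most $(1+\varepsilon)\Delta$, such that each node of $C^\circ$ has at least $(1-\varepsilon)\Delta$ neighbors in $C^\circ$.*

We add to each $C^\circ$ all sparse nodes with at least $0.99\Delta$ neighbors in it. The result is an *almost-clique (AC)* $C$ with *core* $C^\circ$. From now on, "sparse" refers to the nodes in no AC.

At most $\varepsilon(1+\varepsilon)\Delta^2$ edges leave $C^\circ$, so at most $2\varepsilon\Delta$ nodes are added. Hence $(1-\varepsilon)\Delta\le|C|\le(1+3\varepsilon)\Delta$. Each node of $C$ has at least $0.99\Delta$ neighbors in $C^\circ$, and every other node has fewer. For $v\in C$, let $e(v)$ be its number of neighbors outside $C$. Then $e(v)\le0.01\Delta$, and $e(v)\le\varepsilon\Delta$ for core nodes.

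### 2.2 Communication

A *word* has $O(\log n)$ bits. The next lemma is an instance of Newman's argument [New91].

**Lemma 2.3.** *Suppose each node uses a string of $\operatorname{poly}(n)$ random bits. At the cost of an additional failure probability $1/\operatorname{poly}(n)$, we may treat each such string as one word.*

*Proof.* Fix the input, a node $v$, and the strings of all other nodes. Failure is then a Boolean function of the string of $v$, and only $2^{\operatorname{poly}(n)}$ functions arise in this way. By Hoeffding's inequality and a union bound, for every constant $c$ there is a list of $\operatorname{poly}(n)$ strings on which each of these functions has its true mean up to $n^{-c}$.

All nodes find the same list by exhaustive search, and each uses a random entry, which it can name by its index. Switching the nodes to this rule one at a time changes the failure probability by at most $n^{1-c}$. ∎

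**Lemma 2.4.** *W.h.p., inside each AC, any set of messages in which every node sends and receives $O(\Delta)$ words can be delivered in $O(1)$ rounds.*

*Proof.* Lenzen [Len13] solves this task deterministically in $O(1)$ rounds on a complete network with $\Theta(\Delta)$ nodes. It remains to simulate one round of the complete network on $C$.

Any two nodes of $C$ have at least $0.95|C|$ common neighbors in $C$. So we can elect a leader, number the nodes by $\mathbb Z_{|C|}$ along a tree of depth two, and distribute the leader's random string. This string defines uniform shifts $z_1,\dots,z_L\in\mathbb Z_{|C|}$, where $L=\Theta(\log n)$.

Encode each word by a binary code of length $L$ and relative distance $1/4$. Bit $l$ of the codeword from $i$ to $j$ travels through node $i+j+z_l$, if that node is a common neighbor. In each of the two hops, a directed edge carries at most one bit for each $l$. By Chernoff, w.h.p. every pair $(i,j)$ loses at most $L/10$ bits, so all words can be decoded. ∎

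### 2.3 Multi-Color Trials

We use the analysis of multi-color trials [SW10] in the following form.

**Lemma 2.5.** *Let $\alpha,p\in(0,1)$ be constants. Consider $\operatorname{poly}(n)$ sets, each with at most $d_0\le2\Delta$ uncolored nodes. Suppose that whenever $d\in[1,d_0]$ bounds the number of uncolored nodes in every set, we can run a phase with the following property. In some fixed order, each node stays uncolored with probability at most $e^{-px}$, where $x=\lceil\alpha\Delta/d\rceil$, conditioned on the random choices of its predecessors. Then $O(T)$ phases color all the sets, w.h.p.*

*Proof.* While $d=\Omega(\Delta)$, Chernoff lets us replace $d$ by $(1-p/4)d$ after each phase. So after $O(1)$ phases, $x$ exceeds any desired constant.

Now put $y=\min\{e^{px/2-1},\sqrt{\Delta/\log n}\}$ and $j=\lfloor d/y\rfloor+1$. The probability that $j$ nodes of a given set stay uncolored is at most
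$$(ed/j)^je^{-pxj}\le e^{-pxj/2}\le\exp\big(-p\alpha\Delta/(2y)\big)\le\exp\big(-\tfrac12p\alpha\sqrt{c_0}\log n\big).$$
We may therefore replace $d$ by $d/y$.

When the first term defines $y$, the new value of $\Delta/d$ is exponential in the old one. This happens $O(\log^*n)$ times before $d<1$. The second term defines $y$ in $O(\log\Delta/\log(\Delta/\log n))=O(T)$ phases. ∎

**Corollary 2.6.** *Let $\sigma>0$ be a constant. In a graph of maximum degree below $2\Delta$, a set whose uncolored nodes all have slack at least $\sigma\Delta$ in it can w.h.p. be colored in $O(T)$ rounds.*

*Proof.* Apply Lemma 2.5 to the closed neighborhoods within the set, with $\alpha=\sigma/2$. Each node draws $x$ uniform colors, which its neighbors know by Lemma 2.3. It keeps the first one that is in its palette and was drawn by no earlier neighbor. If it has $i\le d$ uncolored neighbors in the set, these draw at most $i+\alpha\Delta$ colors. So each draw succeeds with probability at least $\sigma/2$. ∎

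## 3 Ultrafast Δ-Coloring at Near-Logarithmic Degree

### 3.1 Units, Donors and Virtual Edges

**Units.** Let $\bar a$ be the average number of non-neighbors that a node of $C$ has among the other nodes of $C$. Put $M=0$ if $\bar a=0$, and $M=\lfloor\bar a\rfloor+1$ otherwise. We choose $M$ disjoint non-adjacent *pairs* in $C$, and the two nodes of a pair will get the same color. A *unit* is a pair or an unpaired node of the input graph $G$. We set
$$f_C=\Delta+1-|C|+M,$$
so that $C$ has $\Delta+1-f_C$ units. The colors unused in $C$ are *free* and form the set $F_C$.

**Donors.** An unpaired core node $v\in C$ is *regular* if $e(v)\le f_C/\gamma$. Each regular node flips a fair coin to become either a *donor* or a *late* node. Let $D_C$ be the set of donors of $C$.

**Groups.** The *weight* $\omega_C(y)$ of a unit $y$ outside $C$ is the number of nodes of $D_C$ adjacent to it in $G$. The unit is *heavy* for $C$ if $\omega_C(y)\ge f_C/\gamma^4$, and *light* otherwise.

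Split the heavy units into two lists, donors and non-donors. Sort each list by decreasing weight and cut it into consecutive *$C$-groups* of $f_C/\gamma$ units, the last possibly smaller. Any two members of a group are joined by a *virtual edge*. Note that no virtual edge joins a donor to a non-donor.

**Definition 3.1.** The graph $H$ has the units as vertices. Two units are adjacent if they are joined by an edge of $G$, lie in the same AC, or are joined by a virtual edge.

A $\Delta$-coloring of $H$ gives one of $G$. We maintain a proper partial coloring of $H$.

### 3.2 The Algorithm

> **Algorithm 1: $\Delta$-coloring**
> 1. Compute the ACs.
> 2. Choose the pairs, donors and groups, and build $H$.
> 3. Run SlackGeneration on all units except the donors.
> 4. Color the sparse nodes.
> 5. Color all remaining units except the late nodes.
> 6. Run a synchronized color trial on the uncolored late nodes.
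> 7. Run swap phases on the *crowded* ACs, those with more than $11f_C/\gamma$ uncolored nodes.
> 8. Run swap phases on all ACs.

In SlackGeneration, the units are ordered by identifier, except that all sparse nodes come first. Each participating unit, with probability $1/20$, tries a uniform color. It keeps the color unless an earlier $H$-neighbor tries it too.

### 3.3 The Steps in Brief

The guarantees of Step 3 are collected in one lemma, proved in Section 5.

**Lemma 3.2.** *After Step 3, the following hold w.h.p.*

1. *In $H$, every uncolored sparse node has slack $\Omega(\Delta)$ in the set of sparse nodes.*
2. *Every AC has at least $0.4\Delta$ uncolored late nodes.*
3. *Take any proper partial coloring of $H$ that extends the current one, any AC $C$, and any set $F$ of at least $f_C$ colors. Then for at least $90\gamma|F||D_C|$ pairs $(w,c)\in D_C\times F$, no $G$-neighbor of $w$ outside $C$ has color $c$.*

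Parts 1 and 2 provide the slack for Steps 4 and 5. Step 6 leaves $O(f_C+\log n)$ uncolored nodes in each AC. Only donors are ever recolored, and they skip Step 3, so part 3 applies until the end. It supplies the swaps with which Step 7 reduces the number of uncolored nodes to $O(f_C)$, and Step 8 reduces it to zero.

## 4 Details of the Algorithm

When $C$ is clear, we write $f=f_C$ and $D=D_C$.

### 4.1 Steps 1 and 2: Building H

**Lemma 4.1.** *W.h.p., Steps 1 and 2 take $O(1)$ rounds, a CONGEST round on $H$ can be simulated in $O(1)$ rounds, and the following hold for every AC $C$.*

- *(a) $1\le f\le7\varepsilon\Delta$. If $k$ units of $C$ are uncolored, then $|F_C|=k+f-1$.*
- *(b) The numbers of donors and of late nodes are both $(\frac12\pm2\gamma)\Delta$. Moreover, $\sum_y\omega_C(y)\le(1+8\gamma)f|D|$.*
- *(c) A unit with $i$ edges of $G$ to donors of ACs not containing it has at most $\gamma^3i$ virtual neighbors. Thus $H$ has maximum degree at most $1.03\Delta$. A regular node of $C$ has at most $\gamma^2f$ virtual neighbors, and at most $\min\{2f/\gamma,2\varepsilon\Delta\}$ $H$-neighbors outside $C$.*
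- *(d) A set of heavy units with at most one member in each $C$-group has weight at most $0.996|D|$. If it consists of regular nodes, its weight is at most $3\gamma|D|$.*

*Proof.* We first find the pairs when $\bar a>0$. Sample each non-edge of $C$ with probability $\min\{1,20/\bar a\}$. W.h.p. there are $O(\Delta)$ samples, and they are sent to the leader.

Any set $Z\subseteq C$ of at most $2\bar a$ nodes is disjoint from at least $\bar a|C|/2-2\bar a\cdot0.011\Delta\ge\bar a|C|/4$ non-edges. The probability that none of these is sampled is at most $e^{-5|C|}$. By a union bound over $Z$, the sample w.h.p. has no vertex cover of size at most $2\bar a$. Any maximal matching in it then has at least $M$ edges.

(a) Let $\bar e$ be the average of $e(v)$ over $C$. Averaging the degrees gives $|C|-1-\bar a+\bar e\le\Delta$, so
$$f\ge\bar e+M-\bar a\ge\bar e.$$
If $\bar a>0$, then $M>\bar a$ and the integer $f$ is positive. If $\bar a=0$, then $C$ is a clique, so $|C|\le\Delta$ and again $f\ge1$.

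Core nodes have at most $4\varepsilon\Delta$ non-neighbors in $C$, and the at most $2\varepsilon\Delta$ other nodes have at most $0.011\Delta$. Hence $\bar a\le5\varepsilon\Delta$ and $f\le7\varepsilon\Delta$. The formula for $|F_C|$ holds because the units of $C$ form a clique in $H$.

(b) Since $\bar e\le f$, at most $\gamma|C|$ nodes have $e(v)>f/\gamma$. So there are between $(1-2\gamma)\Delta$ and $(1+\varepsilon)\Delta$ regular nodes, and Chernoff gives the counts. The total weight is at most $\sum_{w\in D}e(w)$. This sum has mean at most $f|C|/2$ and independent terms of size at most $f/\gamma$. W.h.p. it is at most $(\frac12+\gamma)f\Delta\le(1+8\gamma)f|D|$.

(c) Each AC $C'$ for which $y$ is heavy gives it at most $f_{C'}/\gamma\le\gamma^3\omega_{C'}(y)$ virtual neighbors. The other claims follow from the bounds on $e(v)$.

(d) In each sorted list, the largest weight in a group is at most the average weight in the previous group. So all groups other than the two first ones together contribute at most $(\gamma/f)\sum_y\omega_C(y)\le2\gamma|D|$.

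A regular node, and in particular a donor, has weight at most $\varepsilon\Delta$. Any outside unit is adjacent to fewer than $0.99\Delta$ nodes of $C^\circ$, so w.h.p. its weight is at most $0.496\Delta\le0.995|D|$. Adding the contributions of the two first groups proves both bounds.

For the implementation we use Lemma 2.4. One node of a pair simulates it, and the other forwards its $O(\Delta)$ words. By (b), fewer than $|C|$ units are heavy for $C$. Each reports to one neighbor in $C$, after which all of $C$ can learn $O(1)$ words about every heavy unit. In particular, $C$ can compute the groups.

Assign each heavy unit its own *mailbox* node in $C$, and let the unit register $f/\gamma$ of its edges into $D$ with that mailbox. Messages along virtual edges enter $C$ over distinct registered edges. They are routed to the recipient's mailbox and leave over the recipient's registered edges. Every node handles $O(\Delta)$ words. ∎

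### 4.2 Steps 4 to 6: Coloring Most Nodes

Step 4 takes $O(T)$ rounds by Lemma 3.2(1) and Corollary 2.6. In Step 5, each participating unit has at most $1.03\Delta$ neighbors, of which at least $0.4\Delta$ are uncolored and do not participate. Its slack is at least $\Delta/3$, so Corollary 2.6 applies again.

In Step 6, the leader of $C$ draws a uniform injection from the uncolored nodes of $C$ to $F_C$. A node keeps its color unless an $H$-neighbor outside $C$ has, or was just assigned, the same color.

**Lemma 4.2.** *After Step 6, w.h.p. every AC has at most $\max\{11f/\gamma,\ c_1\log n\}$ uncolored nodes, where the constant $c_1$ does not depend on $c_0$.*

*Proof.* Fix the choices of all other ACs. Each of the $k$ participants of $C$ has at most $2f/\gamma$ forbidden colors, and $|F_C|\ge k$. The probability that some $j$ participants all fail is at most
$$\binom kj\frac{(2f/\gamma)^j}{k(k-1)\cdots(k-j+1)}=\frac{(2f/\gamma)^j}{j!}.$$
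This is at most $2^{-j}$ for $j\ge11f/\gamma$. ∎

### 4.3 A Swap Phase

A phase is run by a set of ACs, whose uncolored nodes are called *active*. All active nodes are late, and all donors are colored. The phase has a parameter $1\le d\le\kappa\Delta$ and the following precondition.

> **(P)** Each participating AC has at most $d$ active nodes, and each of its regular nodes has at most $d$ active $H$-neighbors outside the AC.

Let $x=\lceil\kappa\Delta/d\rceil$, so that $dx\le2\kappa\Delta$.

> **Algorithm 2: Swap phase**
> 1. Each active $u\in C$ draws $x$ independent uniform *options* $(a,c)\in[\Delta]\times F_C$. All options are ordered by AC, then by node, then by index.
> 2. Each option makes the *request* $(u,a)$. The option is *live* if $a$ is the color of a donor $w\in D_C$ and is not the first entry of an earlier option of $C$. A live option also makes the request $(w,c)$.
> 3. A request $(y,b)$ is *muted for $C$* if $y$ is heavy for $C$ and another member of its $C$-group requested $b$ earlier. A request $(v,b)$ with $v\in C$ is *granted* if
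>    - (i) no $H$-neighbor of $v$ outside $C$ has color $b$ at the start of the phase,
>    - (ii) no virtual neighbor of $v$ requested $b$ earlier, and
>    - (iii) all earlier requests for $b$ by $G$-neighbors of $v$ outside $C$ are muted for $C$.
> 4. The leader goes through the active nodes in order. An option *succeeds* if it is live, both its requests are granted, and no earlier node of $C$ has used $c$ in a swap. Node $u$ executes its first successful option, if any: $u$ takes color $a$, and $w$ takes color $c$.

**Lemma 4.3.** *A swap phase takes $O(1)$ rounds and keeps the coloring of $H$ proper.*

*Proof.* Executed options of one AC use distinct donors and distinct free colors. By (i), no new color conflicts with an old color outside the AC. By (ii), muted requests are never granted. So if two $H$-neighbors in different ACs request the same color and the earlier request is granted, then (ii) or (iii) refuses the later one.

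By Lemmas 2.3 and 2.4, all nodes of $C$ learn the colors and options of $C$. The requests of any node, with their positions in the order, fit in $O(1)$ words. Indeed, an active node sends its random string, and a donor has at most one request. These words go to all $H$-neighbors and to every AC for which the node is heavy. Each node can then decide which of its requests are granted. The $O(dx)=O(\Delta)$ answers are sent to the leader. ∎

For an active node $u\in C$, let $F_u\subseteq F_C$ be the set of colors still free when its turn begins. By Lemma 4.1(a), $|F_u|\ge f$.

**Lemma 4.4.** *Assume (P). For each participating AC $C$ there is an event $\mathcal E_C$, determined by the earlier ACs, that holds w.h.p. and has the following property. Given $\mathcal E_C$ and the choices of all earlier nodes, an active node $u\in C$ stays uncolored with probability at most $\exp(-\gamma x|F_u|/|F_C|)$.*

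*Proof.* Consider the requests $(y,b)$ from earlier ACs in which $y$ is light for $C$ and $b\in F_C$. Let $\mathcal E_C$ be the event that their weights $\omega_C(y)$ sum to at most $\gamma f|D|$.

We bound this sum by charging each earlier option $(a,c)$ of a node $y\in C'$. We charge $\omega_C(y)$ if $y$ is light and $a\in F_C$. We also charge $\omega_C(w)$ if $a$ is the color of a light donor $w\in C'$. Different options have independent charges, each at most $2f/\gamma^4$.

By (P) and Lemma 4.1(b), the active nodes outside $C$ have total weight at most $\min\{d,2f\}|D|$. Also $|F_C|\le d+f$. So the charges of the first kind have total mean at most
$$\min\{d,2f\}|D|\cdot x(d+f)/\Delta\le6\kappa f|D|.$$
Each AC has at most $2\kappa\Delta$ options, so those of the second kind have total mean at most $2\kappa\cdot2f|D|$. Together this is $\gamma f|D|/2$, and Chernoff shows that $\mathcal E_C$ holds w.h.p.

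Now fix an option of $u$ and everything before it, and assume $\mathcal E_C$. We count the pairs $(w,c)\in D\times F_u$ for which the option formed by the color of $w$ and by $c$ would succeed. Start with the $90\gamma|F_u||D|$ pairs of Lemma 3.2(3), and remove the following.

- *Pairs blocked by a virtual neighbor of $w$.* These neighbors are donors, each with one color and at most one request. This removes at most $2\gamma^2f|D|$ pairs.
- *Pairs blocked by a request of a light unit.* By $\mathcal E_C$, there are at most $\gamma f|D|$.
- *Pairs blocked by an unmuted request of a heavy unit.* For each color, at most one unit per group has such a request, and it is a regular node. By Lemma 4.1(d), there are at most $3\gamma|F_u||D|$ such pairs.
- *Pairs for which the option is not live or the request of $u$ is refused.* Earlier options of $C$ exclude at most $2\kappa\Delta$ colors, and this covers the requests of virtual neighbors of $u$ inside $C$. Active neighbors outside $C$ exclude at most $2\kappa\Delta$ colors, and the other outside neighbors at most $4\varepsilon\Delta$. So at most $\gamma|D|$ donors are affected.

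At least $80\gamma|F_u||D|\ge\gamma|F_u|\Delta$ pairs remain. Each of the $x$ options of $u$ therefore succeeds with conditional probability at least $\gamma|F_u|/|F_C|$. ∎

Below, we count a failure in $C$ only if $\mathcal E_C$ holds. W.h.p. this changes nothing.

### 4.4 Steps 7 and 8: Finishing the ACs

**Lemma 4.5.** *W.h.p., no AC is crowded after $O(T)$ phases of Step 7.*

*Proof.* In each phase, the currently crowded ACs participate. Let $d$ bound their numbers of uncolored nodes, starting with $d=c_1\log n\le\kappa\Delta$. A regular node of a crowded AC has at most $2f/\gamma<d$ outside $H$-neighbors, so (P) holds. Also $|F_C|\le2d$.

Put $y=(\Delta/\log n)^{1/4}$. If more than $d/y$ nodes of $C$ stay uncolored, then each of them fails at a time when $|F_u|\ge d/y$. By Lemma 4.4 and a union bound over the set of failing nodes, this has probability at most
$$2^d\exp\Big(-\frac{\gamma x}{2y}\cdot\frac dy\Big)\le n^{c_1}\exp\big(-\tfrac12\gamma\kappa\sqrt{c_0}\log n\big).$$
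So we may replace $d$ by $d/y$. After $O(T)$ phases, $d<1$. ∎

**Lemma 4.6.** *W.h.p., $O(T)$ phases of Step 8 color all remaining nodes.*

*Proof.* Each AC has at most $11f/\gamma\le\kappa\Delta$ uncolored nodes, and each regular node has at most $2\varepsilon\Delta\le\kappa\Delta$ outside $H$-neighbors. So (P) holds for $d_0=\kappa\Delta$.

Throughout the step, $|F_u|/|F_C|\ge f/(f+11f/\gamma)\ge\gamma/12$. By Lemma 4.4, we can apply Lemma 2.5 with $\alpha=\kappa$ and $p=\gamma^2/12$. The sets are the ACs and the outside $H$-neighborhoods of regular nodes. ∎

### 4.5 Proof of Theorem 1.1

Steps 1, 2, 3 and 6 take $O(1)$ rounds, and the other steps take $O(T)$ rounds. W.h.p. they produce a $\Delta$-coloring of $H$, and hence of $G$. If $\Delta\ge(\log n)^{1+1/\log^*n}$, then $T\le2\log^*n$. ∎

## 5 Slack Generation

We now prove Lemma 3.2. Part 2 follows from Lemma 4.1(b) and Chernoff.

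**Proof of part 1.** Let $H'$ be the subgraph of $H$ induced by the sparse nodes. For a sparse node $v$, let $i(v)$ be its number of $G$-neighbors in ACs, and let $\nu(v)\le\gamma^3i(v)$ be its number of virtual neighbors. Then
$$\deg_{H'}(v)\le\Delta-i(v)/2\le\Delta-\nu(v).\tag{1}$$

There is a constant $\zeta>0$ such that $v$ is $\zeta\Delta$-sparse in $G$. We claim that it is $(\zeta\Delta/8)$-sparse in $H'$. Let $X$ be its neighborhood in $H'$.

- If $\nu(v)\ge\zeta\Delta/4$, then $|X|\le\Delta-\zeta\Delta/4$ by (1), and the claim follows.
- If $\sum_{u\in X}\nu(u)\ge\zeta\Delta^2/4$, then by (1), $X$ spans at most $\frac12\sum_{u\in X}(\Delta-1-\nu(u))\le\binom\Delta2-\zeta\Delta^2/8$ edges.
- Otherwise, $X$ spans at most $\nu(v)\Delta+\sum_{u\in X}\nu(u)\le\zeta\Delta^2/2$ more edges than the neighborhood of $v$ in $G$.

On $H'$, Step 3 keeps every color that the rule of Lemma 2.1 keeps. So if we ignore the units in ACs, $v$ w.h.p. has slack at least $\sigma\Delta$ for a constant $\sigma>0$. By (1), this slack is also at least $i(v)/2$, and hence at least $\sigma\Delta/2+i(v)/4$.

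By Chernoff, at most $i(v)/10+\sigma\Delta/4$ of the $H$-neighbors of $v$ in ACs try a color. Thus slack $\sigma\Delta/4$ remains. ∎

**Proof of part 3.** By averaging over subsets, it suffices to treat $|F|=f$. The number of blocked pairs in $D\times F$ is at most the weight of the units with a color in $F$. Let $W$ be the total weight of the light units.

Suppose first that $W\le0.002f|D|$. Each color appears at most once in each group. By Lemma 4.1(d), at most $(0.996+0.002)f|D|$ pairs are blocked, which suffices.

Now suppose $W>0.002f|D|$. Every light weight is below $f/\gamma^4=O(W/\Delta)$, so the Chernoff bounds below hold w.h.p.

Given $D$, each outside unit is independently a non-donor that tries a color with probability at least $1/40$. So light units of total weight at least $W/50$ try a color. Also, every unit has at most $\Delta/4$ neighbors that try a color. Fix who tries, and reveal the colors in order. Each trying unit keeps its color with conditional probability at least $3/4$. Hence Step 3 colors light units of total weight at least $W/100$.

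For a fixed $F$, the light units that try a color in $F$ have expected weight at most $Wf/\Delta\le7\varepsilon W$. This weight exceeds $W/200$ with probability at most
$$(1400e\varepsilon)^{\gamma^4W/(200f)}\le4^{-\Delta},$$
since $\varepsilon$ is small enough. We can therefore take a union bound over all $F$.

So for every $F$, units of total weight at least $W/200\ge100\gamma f|D|$ hold colors outside $F$, and they keep these colors in every extension. By Lemma 4.1(b), at most $(1+8\gamma-100\gamma)f|D|$ pairs are blocked. ∎

## 6 The Lower Bound

This section proves Theorem 1.2. Its notation is independent of the earlier sections.

### 6.1 The Hard Instances

Let $L=\log^*\Delta\ge\log^*n-1$, and set
$$t=r+1,\qquad z=\log^{(4r+10)}\Delta,\qquad q=\lfloor z\Delta\rfloor,\qquad s=2L^2,$$
$$m=\lfloor\Delta/4\rfloor,\qquad D=\lfloor\Delta^{1/L^2}\rfloor,\qquad d=\lfloor D/(t+1)\rfloor,\qquad\rho=dm/D.$$
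For large $n$, we have $t\le L/10$, $\ z\ge L^{10L}$, $\ q\le D^s$ and $(\log\Delta)^{12t}\le D^{1/10}$.

For a set $P\subseteq[D]$ of *ports*, take the infinite tree in which every vertex has exactly one incident edge labeled by each port. We call its vertices *sites* and its edges *links*. Each site hosts a clique of $m$ nodes. Across each link, each of the $m^2$ pairs of nodes is an edge independently with probability $1/D$. This bipartite graph is the *seed* of the link. The sites have i.i.d. seeds from a finite probability space, which we may enlarge with fresh randomness.

The *$i$-view* of a site consists of the seeds of all sites within distance $i$ and of the links between them. An *$i$-local rule* computes the outputs of the nodes of a site from its $i$-view, by the same function at every site. The *$i$-view of a link* consists of its seed and the $i$-views of its two ends. Two independence properties follow from the tree structure.

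- **(I1)** Given the $i$-view of a site, the $i$-views of its links are independent.
- **(I2)** Given the $i$-view of a link, the $(i+1)$-views of its two ends are independent.

In expectations, $v$ is a uniform node of a fixed root site. For a quantity defined on links, its *rate* over a set of ports is $1/m$ times its expected sum over the root's links with these ports. By symmetry, the two ends of a link contribute equally to the counts of nodes below.

### 6.2 Local Rules Cannot Reserve Many Colors

We start with a standard bound on influences.

**Lemma 6.1.** *Let $\xi_1,\dots,\xi_k$ be independent, and let $Z\in[0,1]$ have mean $\mu>0$. Then $\sum_i\Pr\big[\mathbb E[Z\mid\xi_i]<\mu/2\big]\le7\ln(1/\mu)$.*

*Proof.* Let $Y$ count the events in the sum that occur, and let $\nu=\mathbb EY$. Then $\mathbb E[ZY]\le\mu\nu/2$. Jensen's inequality under the density $Z/\mu$, followed by independence, gives
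$$\mu2^{-\nu/2}\le\mathbb E[Z2^{-Y}]\le\mathbb E[2^{-Y}]\le e^{-\nu/2}.$$
So $\nu\le2\ln(1/\mu)/(1-\ln2)$. ∎

Consider a local rule that gives each node a list $A(v)\subseteq[q]$. Let $\|A\|=\mathbb E|A(v)|$. The *multiplicity* of $A$ is the largest number of lists in one site that can share a color. Let $n_e(v)$ be the number of neighbors $u$ of $v$ across port $e$ with $A(u)\cap A(v)\ne\emptyset$. Put $n_e^+(v)=n_e(v)$ if $n_e(v)\ge2$, and $n_e^+(v)=0$ otherwise.

**Lemma 6.2.** *If the list sizes and the multiplicity are at most $B=D^{1/10}$, then $\mathbb E\sum_en_e^+(v)\le60s(\|A\|+q^{-2})$.*

*Proof.* Replace the tree by a finite $|P|$-regular bipartite graph of large girth, properly edge-colored by $P$. This does not change the expectations. Let $n_0$ be the resulting number of nodes; we will let $n_0\to\infty$.

A *cherry* consists of two edges from a node to two nodes of one adjacent site whose lists both meet its own. Let $Y=\sum_{v,e}n_e^+(v)$, summed over all nodes. Using, on each link, the end that contributes more to $Y$, we find at least $Y/6$ edge-disjoint cherries.

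Fix an integer $l$ with $n_0/q^2\le l\le n_0q$. There are at most $(en_0q/l)^l\le q^{4l}$ list assignments of total size at most $l$. Each one that obeys the bound $B$ has at most $lDB^4$ potential cherries. The probability that $i=10sl$ edge-disjoint ones are all present is at most
$$\frac{(lDB^4)^i}{i!\,D^{2i}}\le D^{-i/2}\le q^{-5l}.$$

Take a union bound over all assignments and all $l$. With probability $1-o(1)$, every assignment that obeys the bound $B$ satisfies $Y\le60s\big(\sum_v|A(v)|+\lceil n_0/q^2\rceil\big)$. This includes the assignment produced by the rule. As $Y/n_0$ is bounded, taking expectations finishes the proof. ∎

A *conflict* on a link is an edge $uv$ across it together with a color $c\in A(u)\cap A(v)$. It is *covered* by marking $(u,c)$ or $(v,c)$ on that link. Given a set $P'$ of $d$ ports, let $\operatorname{cov}(A)$ be the rate over $P'$ of the least number of marks that cover all conflicts.

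**Lemma 6.3.** *If $A$ is $t$-local and has multiplicity at most $(\log\Delta)^{10t}$, then*
$$\|A\|^2\le z^2\big(\operatorname{cov}(A)+\|A\|+1\big).$$

*Proof.* First consider a single color, so that $A$ is a set of nodes. Let $\alpha=\Pr[v\in A]$, and let $Q(A)$ be the rate over $P'$ of edges with both ends in $A$. Put $J=\log^*q+2$. We show by induction on $i\le t$ that every $i$-local set of multiplicity at most $(\log\Delta)^{12t-2i}$ satisfies
$$Q(A)\ge\rho\alpha^2(4J)^{-2i}-64s\alpha.\tag{2}$$
For $i=0$, independence gives $Q(A)=\rho\alpha^2$. For $i\ge1$, we may assume $\alpha>2q^{-2}$, as otherwise the right side is not positive.

Let $\mu(v)$ be the probability that $v\in A$ given the $(i-1)$-view of its site. Let $\mu_e(v)$ be this probability given the $(i-1)$-view of its link $e$.

Define $a_0=1$ and $a_{l+1}=\min\{2^{a_l},2\log q\}$. The at most $J$ intervals $(2^{-a_l},1/a_l]$ cover $(q^{-2},1]$. So one of them, $I=(2^{-a},1/a]$, satisfies $\mathbb E[\mu(v)\mathbf 1_{\mu(v)\in I}]\ge\alpha/(2J)$.

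Form an $(i-1)$-local set $A'$ by including each node with $\mu(v)\in I$ with probability $a\mu(v)$. Each site uses fresh randomness and dependent rounding, so that it includes at most $\lceil a\sum_v\mu(v)\rceil$ nodes. The multiplicity grows by a factor of at most $\log^2\Delta$, and $\alpha'=\Pr[v\in A']$ lies in $[a\alpha/(2J),\,a\alpha]$.

Call $v\in A'$ *weak* on $e$ if $\mu_e(v)<\mu(v)/2$. By (I1) and Lemma 6.1, the rate of weak nodes, counting both ends of a link, is at most $10a\alpha'\le10a^2\alpha$. A weak node lies on at most $1+n_e^+(v)$ edges inside $A'$ across $e$. By Lemma 6.2, the edges inside $A'$ with no weak end have rate at least $Q(A')-10a^2\alpha-180sa\alpha$.

By (I2), an edge $uv$ contributes $\mu_e(u)\mu_e(v)$ to $Q(A)$. If $\mu_e\ge\mu/2$ at both ends, this is at least $1/(4a^2)$ times the probability that both ends join $A'$. Hence
$$Q(A)\ge\frac{Q(A')-190sa^2\alpha}{4a^2}\ge\rho\alpha^2(4J)^{-2i}-\frac{64+190}4\,s\alpha,$$
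which proves (2).

For lists, let $A_c$ be the set of nodes whose list contains $c$. A mark $(v,c)$ covers at most $1+n_e^+(v)$ conflicts, where $n_e^+$ refers to $A_c$. So Lemma 6.2 gives
$$\sum_cQ(A_c)\le\operatorname{cov}(A)+120s(\|A\|+1).$$
By (2) and Cauchy–Schwarz, the left side is at least $\rho\|A\|^2(4J)^{-2t}/q-64s\|A\|$. The lemma follows because $184sq(4J)^{2t}/\rho\le z^2$. ∎

### 6.3 Claims and Schemes

For $0\le j\le t$, let $P_j=\{jd+1,\dots,D\}$ and
$$\lambda(k)=\log(4k),\qquad\ell_j(k)=\lambda(k)^{10\cdot4^j},\qquad\beta_j(k)=\ell_j(k)\,k^{2-3^{-j}}.$$

A *type* of level $j$ is a sequence $\tau=(k_0,\dots,k_j)$ of powers of two with $1=k_0\le\dots\le k_j$. Its *scale* is $k_j$. At most $\lambda(k)^j$ such types have scale at most $k$.

A *claim* of level $j$ is a triple $(\tau,S,b)$. Here $\tau$ is a level-$j$ type of some scale $k$, $S\subseteq[q]$, and $b$ gives each port $e\in P_j$ an integer $b_e\ge0$. We require
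$$k/\ell_j(k)\le|S|\le k\qquad\text{and}\qquad\sum_eb_e\le\beta_j(k).$$
An edge across port $e$ is *violated* if its ends make claims $(\tau,S,b)$ and $(\tau,\tilde S,\tilde b)$ of the same type with $|S\cap\tilde S|>b_e+\tilde b_e$. On each link, fix a minimum vertex cover of the violated edges and call its nodes *faulty*.

Let $K_0=\frac12\log\Delta$ and $K_{j+1}=\log^{(4)}K_j$. Then $\log^{(4)}K_t\ge z$, which implies
$$\lambda(k)^{10z}\le k^{1/(10z)}\qquad\text{for all }k\ge K_t^{1/5}.\tag{3}$$
Since $s\le z$ and $10\cdot4^t\le z$, inequality (3) lets us absorb the factors $z$, $s$ and $\ell_j(k)$ below.

**Definition 6.4.** A *$j$-scheme* is a $(t-j)$-local rule on the tree with ports $P_j$, in which each node makes a level-$j$ claim or *gives up*, such that:

1. all scales are at most $K_j$, and each (type, color) pair occurs in at most $K_0^{10j}$ claims per site;
2. $v$ gives up with probability at most $1/\log K_j$;
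3. the rate of faulty nodes over $P_j$ is at most $2^{-K_j}$.

**Lemma 6.5.** *If $j<t$ and a $j$-scheme exists, then a $(j+1)$-scheme exists.*

### 6.4 Eliminating a Round

We prove Lemma 6.5 in five steps. Write
$$i=t-j,\qquad K=K_j,\qquad K'=K_{j+1},\qquad y=(K')^{1/5},\qquad\theta=3^{-j}.$$

#### Step 1: Shortlists

We spend the $d$ ports of $P'=P_j\setminus P_{j+1}$ to confine each node to a few colors.

For a site $X$, consider the sites at distance exactly $i$ that are reached using only ports of $P_{j+1}$. Let $Z(X)$ consist of their seeds and the seeds of the last links leading to them. A *sample* of $X$ is the output of the scheme at $X$ when $Z(X)$ is replaced by a fresh copy, which is stored in the seed of $X$.

Each site takes $R=\lfloor K^{10}\rfloor$ samples. The *shortlist* $U$ of a node is the set of (type, color) pairs that it claims in these samples. Each pair lies in at most $K_0^{10(j+1)}$ shortlists per site. Call $U$ *short* if $|U|\le y^4$ and all its types have scale at most $y$.

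**Claim 6.6.** *The probability that $v$ makes a claim $(\tau,S,b)$ with $\{\tau\}\times S\not\subseteq U$ is at most $1/K$. The probability that $U$ is not short is $o(1/\log K')$.*

*Proof.* Let $XY$ be a link with a port in $P'$. Then $Z(X)$ is outside the view of $Y$, and $Z(Y)$ is outside the view of $X$. So a sample of $X$ and a sample of $Y$, together with the seed of the link, are distributed like the true outputs.

For every pair of samples, mark all colors claimed by its faulty nodes. This covers every conflict that comes from a violated edge. Even with $R+1$ samples, these marks have rate at most $(R+1)^2K2^{-K}\le1$.

Fix a type $\tau$ of scale $k$, and write $\beta=\beta_j(k)$ and $\ell=\ell_j(k)$. Let $A(v)$ be the set of colors that $v$ claims with type $\tau$ in $R+1$ samples. For each $c\in A(v)$, take the first such claim containing $c$, and mark $(v,c)$ on the at most $\beta$ ports where it has $b_e>0$. Every remaining conflict comes from a violated edge. So $\operatorname{cov}(A)\le2\beta\|A\|+1$, and Lemma 6.3 gives
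$$\|A\|\le5z^2\beta.\tag{4}$$

Among $R+1$ samples, at most $|A(v)|$ contain a color of type $\tau$ that no other sample contains. The true output and the $R$ samples are exchangeable. So the true claim has type $\tau$ and is not contained in $U$ with probability at most $5z^2\beta/(R+1)$. Summing over the types proves the first assertion.

Next, let $A(v)$ be the set $S$ in the first sample in which $v$ has type $\tau$, and let $b$ belong to that claim. If there is no such sample, let $A(v)=\emptyset$. Then $p_\tau=\Pr[A(v)\ne\emptyset]$ is at most $\ell\|A\|/k$.

On each edge that is not violated, mark the common colors at the end with the larger $b_e$. Node $v$ gets at most $\min\{k,2b_en_e(v)\}$ marks on port $e$. This is at most $2b_e$ if $n_e(v)\le1$, and at most $\sqrt{2kb_en_e^+(v)}$ otherwise. In both cases it is at most
$$2k^{\theta/2}b_e+k^{1-\theta/2}n_e^+(v).$$
By Lemma 6.2,
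$$\operatorname{cov}(A)\le1+4k^{\theta/2}\beta p_\tau+120sk^{1-\theta/2}(\|A\|+1)=O(s\ell^2k^{1-\theta/2})\,(\|A\|+1).$$
Lemma 6.3 now yields $p_\tau=O(z^2s\ell^3k^{-\theta/2})$.

For $k>y$, inequality (3) shows that the $p_\tau$ of all types of scale $k$ sum to at most $\lambda(k)^{-3}$. Summing over the powers of two, $U$ contains a scale above $y$ with probability $O(\lambda(y)^{-2})$. By (3) and (4), the expected number of pairs in $U$ of scale at most $y$ is at most $y^3$. Markov's inequality completes the proof. ∎

We now pass to the tree with ports $P_{j+1}$. The new seed of a site consists of its old seed and everything within distance $i$ behind its $P'$-links. These new seeds are i.i.d. On the new tree the scheme is still $i$-local, but the shortlists are $(i-1)$-local.

From now on, "view" means $(i-1)$-view in the new tree. A node whose shortlist is not short gives up.

#### Step 2: Prices

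Fix a node $v$ with a short $U$, and fix the view of its site. Let $\mathcal F$ be the set of pairs $\sigma=(\tau,S)$ with $\{\tau\}\times S\subseteq U$ that satisfy the size condition of a claim. Let $\beta_\sigma\le y^3$ be the budget of $\tau$. Note that $|\mathcal F|\le2^{y^4}$.

The *price* $p_e(\sigma)$ is the least integer $p\in[0,\beta_\sigma]$ such that
$$\Pr[v\text{ claims }\sigma\text{ with }b_e\le p\mid\text{view of link }e]\ge1/K.$$
If there is no such integer, the price is $\infty$. By (I1), the functions $p_e$ are independent. Let $\mathcal P_e$ be the law of $p_e$. Call $\sigma$ *affordable* if $\sum_ep_e(\sigma)\le\beta_\sigma$, and call $v$ *stuck* if no $\sigma\in\mathcal F$ is affordable.

Let $\mu$ be the probability that $v$ claims $\sigma$, and suppose $\mu\ge4/K$. If $p_e(\sigma)>0$, then one of two things holds given the view of $e$. Either $\sigma$ is claimed with probability below $\mu/2$, or it is claimed with $b_e>0$ with probability above $\mu/4$. By Lemma 6.1 and Markov's inequality, the expected number of such ports is at most $7\ln K+4y^3$.

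On each such port, $\sigma$ is claimed with $b_e<p_e(\sigma)$ with conditional probability below $1/K$. A claim with $b_e\ge p_e(\sigma)$ on all ports is affordable. Including the case $\mu<4/K$, the probability that $\sigma$ is claimed but unaffordable is at most $(4+7\ln K+4y^3)/K$.

Now sum over $\sigma$ and average over views. Together with Claim 6.6 and Definition 6.4(2), this gives
$$\Pr[U\text{ is short and }v\text{ is stuck}]\le2/\log K.$$

Put $\Lambda=4^{K'}$ and $W=2^{K'}$, so that $\Lambda^W\le\sqrt{\log K}$. A node also gives up if its probability of being stuck, given its view, exceeds $\Lambda^{-W}/2$. This happens with probability at most $4/\sqrt{\log K}$. No other node will give up, so the new scheme satisfies Definition 6.4(2).

#### Step 3: A minimax argument

Fix a node that has not given up. A *tilt* is a family of laws $\mathcal Q_e\le\Lambda\mathcal P_e$, one for each port, from which the prices are drawn independently.

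Under any tilt, $v$ is stuck with probability at most $1/2$. To see this, note that prices are nonnegative integers or $\infty$. So being stuck is certified by the prices on at most $|\mathcal F|(y^3+1)\le W$ ports. We can sample $\mathcal P_e$ by first sampling $\mathcal Q_e$, keeping the result with probability $1/\Lambda$, and otherwise redrawing it from a suitable law. The certificate survives with probability at least $\Lambda^{-W}$, which gives the bound.

Let $x_\sigma\in\mathbb R^U$ be the uniform distribution on $\{\tau\}\times S$. For weights $\pi\ge0$ on $\mathcal F$ of total at most $1$, put $x_\pi=\sum_\sigma\pi(\sigma)x_\sigma$. Let $\mathcal X$ be the compact convex set of those $x_\pi$ that have total mass at least $1/2$. For $x\in\mathcal X$ and a price function $p$, define
$$H(x)=\sum_{a\in U}x(a)\ln\frac1{x(a)},\qquad g(x,p)=\min_\pi\Big[\sum_\sigma\pi(\sigma)\frac{p(\sigma)}{\beta_\sigma}+\sum_{a\in U}\Big(\frac{x(a)}2-x_\pi(a)\Big)_+\Big].$$
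The minimum is over weights supported on finite prices, and $(\cdot)_+$ is the positive part. Both $g$ and $-H$ are continuous and convex in $x$.

Given a tilt, choose an affordable $\sigma$ as a function of the prices, whenever one exists. Let $x\in\mathcal X$ be the mean of $x_\sigma$, counting $0$ when $v$ is stuck. To bound $g(x,p_e)$, take $\pi$ to be the law of $\sigma$ given $p_e$.

Summed over all ports, the first terms of $g$ have expectation at most $1$, by affordability. The second terms have expectation at most $3.5H(x)$, by Lemma 6.1 applied to each $Z=x_\sigma(a)$. So for every tilt there is an $x\in\mathcal X$ with
$$\sum_e\mathbb E_{\mathcal Q_e}\,g(x,p_e)-3.5H(x)\le1.$$

The left side is continuous, convex in $x$, and affine in the tilt, and both range over compact convex sets. By the minimax theorem [Sio58], a single $x\in\mathcal X$ works for all tilts:
$$\sum_e\max_{\mathcal Q_e}\ \mathbb E_{\mathcal Q_e}\,g(x,p_e)\le\Gamma:=1+3.5H(x).\tag{5}$$
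Node $v$ chooses such an $x$ as a function of its view. Write $g_e=g(x,p_e)$.

#### Step 4: The new claim

Consider $a=(\tau,c)$ with $x(a)>0$. Let $k'$ be the least power of two that is at least $1/x(a)$ and at least the scale of $\tau$. Put $a$ into the *bucket* $(\tau,k')$. The size condition of claims gives
$$1/k'\le x(a)\le\ell_j(k')/k'.\tag{6}$$

Since $x$ has mass at least $1/2$, we have $\Gamma\le\sum_{\text{buckets}}3\lambda(k')\,x(\text{bucket})$. Also $\sum_{\text{buckets}}\lambda(k')^{-j-2}\le\sum_{l\ge2}l^{-2}<1$. So some bucket $(\tau,k')$ satisfies
$$1\le\Gamma\le3\lambda(k')^{j+3}\,x(\text{bucket})\le3\lambda(k')^{j+3}.\tag{7}$$

The new claim has type $(\tau,k')$, and its set $S'$ consists of the colors in this bucket. By (6) and (7), $k'/\ell_{j+1}(k')\le|S'|\le k'$. Since $|S'|\le y^4$, inequality (3) forces $k'\le y^5=K'$. As $\{\tau\}\times S'\subseteq U$, Definition 6.4(1) holds.

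To define the budgets, let
$$\Phi=20\,\ell_j(k')^3(k')^{2-\theta/3}\qquad\text{and}\qquad h_e=\lfloor2\Phi g_e\rfloor.$$
Let $b'_e\ge0$ be the least integer with $\mathcal P_e[h_e>b'_e]\le1/\Lambda$. By minimality, some $\mathcal Q_e\le\Lambda\mathcal P_e$ is supported on $\{h_e\ge b'_e\}$ and gives mass $\Lambda\mathcal P_e[h_e>b'_e]$ to $\{h_e>b'_e\}$. So (5) and (7) imply
$$\sum_e\big(b'_e+\Lambda\mathcal P_e[h_e>b'_e]\big)\le2\Phi\Gamma\le\beta_{j+1}(k').\tag{8}$$
The last step uses $120\le\lambda(k')^7$ and $30\cdot4^j+j+10\le10\cdot4^{j+1}$. Thus $((\tau,k'),S',b')$ is a claim of level $j+1$, and it is computed by an $(i-1)$-local rule.

#### Step 5: Violations

Let $vu$ be an edge across port $e$ whose ends have the same new type $(\tau,k')$. Tildes denote the quantities of $u$. Call the edge *consistent* if
$$|S\cap\tilde S|\le p_e(\tau,S)+\tilde p_e(\tau,\tilde S)\qquad\text{for all }(\tau,S)\in\mathcal F,\ (\tau,\tilde S)\in\tilde{\mathcal F}.$$

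**Claim 6.7.** *A consistent edge satisfies $|S'\cap\tilde S'|\le\Phi(g_e+\tilde g_e)$, and hence $|S'\cap\tilde S'|\le h_e+\tilde h_e$.*

*Proof.* Let $k$ be the scale of $\tau$, and write $\beta=\beta_j(k)$ and $\ell=\ell_j(k)$. Let $\pi$ and $\tilde\pi$ attain $g_e$ and $\tilde g_e$. We look only at coordinates of type $\tau$.

*Case $k'\le k^3$.* By (6), at most $4k'g_e$ colors of $S'$ have $x_\pi<x/4$, and likewise for $u$. Every other common color has $x_\pi x_{\tilde\pi}\ge(4k')^{-2}$. Consistency gives
$$\sum_cx_\pi(\tau,c)\,x_{\tilde\pi}(\tau,c)=\sum_{S,\tilde S}\pi(\tau,S)\,\tilde\pi(\tau,\tilde S)\frac{|S\cap\tilde S|}{|S||\tilde S|}\le\frac{\ell^2\beta}{k^2}(g_e+\tilde g_e).$$
So $|S'\cap\tilde S'|\le\big(4k'+16(k')^2\ell^3k^{-\theta}\big)(g_e+\tilde g_e)\le\Phi(g_e+\tilde g_e)$.

*Case $k'>k^3$.* Call a color *safe* for $v$ if it lies in a set of type $\tau$ and price $0$. By consistency, no color is safe for both ends.

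The mass of $x/2$ on the unsafe colors is at most the $\pi$-weight of the type-$\tau$ sets of positive price, plus the second sum in $g$. This is at most $\beta g_e$. By (6), $S'$ has at most $2k'\beta g_e$ unsafe colors, and likewise for $u$. Finally, $2k'\beta\le2\ell(k')^{5/3}\le\Phi$.

The second inequality of the claim follows because $|S'\cap\tilde S'|$ is an integer not exceeding $2\Phi\max\{g_e,\tilde g_e\}$. ∎

So every newly violated edge is inconsistent or has an end with $h_e>b'_e$. By (8), nodes with $h_e>b'_e$ have rate at most $2(K')^3/\Lambda$.

By (I2), an inconsistent edge is violated in the old scheme with probability at least $K^{-2}$, given the view of its link. One of its ends is then faulty in the old scheme with conditional probability at least $K^{-2}/2$. By Markov's inequality, such nodes have rate at most $2K^22^{-K}$.

These two kinds of nodes cover all newly violated edges, and their total rate is below $2^{-K'}$. This establishes Definition 6.4(3) and proves Lemma 6.5. ∎

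### 6.5 Proof of Theorem 1.2

Suppose an $r$-round algorithm uses the palette $[q]$. At the cost of another $1/n$ in failure probability, we may assume that it uses finitely many random bits.

**The algorithm gives a $0$-scheme.** Let the seed of a site hold random bits and independent uniform identifiers for its nodes. Simulating the algorithm is then a $t$-local rule. On views that are not legal inputs, the rule outputs arbitrary colors.

The sites within distance $t+1$ of the root contain at most $2mD^{t+1}\le\frac12\Delta^{1+1/\log^*n}\le n/2$ nodes. Pad this graph to $n$ nodes with a star that has $\Delta$ leaves and with isolated nodes. By Chernoff, with probability $1-O(1/\Delta)$ all identifiers are distinct and all nodes in sites have degree at most $3m$. The graph is then a legal input. So with probability $1-O(1/\Delta)$, no edge at the root site is monochromatic.

A node gives up if another node of its site has the same color. Otherwise it claims its color, with scale $1$ and $b=0$. The rate of faulty nodes is $O(D/\Delta)\le2^{-K_0}$, so this is a $0$-scheme. By Lemma 6.5, a $t$-scheme exists.

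**No $t$-scheme exists.** Such a scheme is $0$-local. Put $K=K_t$ and fix $d$ ports of $P_t$. Let each claiming node pick the smallest color of its set. Let $N_e(\tau,c)$ be the expected number of nodes in a site that have type $\tau$, pick $c$, and have $b_e=0$.

Budgets are at most $K^3\le d/2$, and $v$ makes a claim with probability at least $1/2$. So $\sum N_e(\tau,c)\ge md/4$. There are at most $K$ types, so Cauchy–Schwarz gives
$$\sum_{e,\tau,c}N_e(\tau,c)^2\ge\frac{m^2d}{16Kq}.$$

The left side is the expected number of node pairs across the $d$ links that have the same type, the same picked color, and $b_e=0$ on both sides. The claims are independent of the link seeds, so each such pair is a violated edge with probability $1/D$.

A node lies in at most $K_0^{10t}\le D/4$ such pairs per link. So each of these edges shares no node with another one on its link with conditional probability at least $1/2$. These isolated edges form a matching, and each of them contains a faulty node. Hence the rate of faulty nodes is at least
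$$\frac{\rho}{32Kq}\ge\frac1{z^2K}>2^{-K}.$$
This contradicts Definition 6.4(3). ∎

## A Concentration Inequalities

**Lemma A.1** (Chernoff bounds). *Let $X$ be a sum of variables $X_i\in[0,w]$, let $\mu=\sum_i\mu_i$ for given numbers $\mu_i$, and let $0<\delta\le1$.*

- *If always $\mathbb E[X_i\mid X_1,\dots,X_{i-1}]\le\mu_i$, then $\Pr[X\ge(1+\delta)\mu]\le e^{-\delta^2\mu/(3w)}$, and $\Pr[X\ge a]\le(e\mu/a)^{a/w}$ for all $a\ge\mu$.*
- *If always $\mathbb E[X_i\mid X_1,\dots,X_{i-1}]\ge\mu_i$, then $\Pr[X\le(1-\delta)\mu]\le e^{-\delta^2\mu/(2w)}$.*

## References

- [ACK19] S. Assadi, Y. Chen, S. Khanna. Sublinear algorithms for (Δ+1) vertex coloring. SODA 2019.
- [BBA+26] A. Balliu, S. Brandt, F. d'Amore, K. Kashyap, F. Kuhn, Y. Maus, D. Olivetti, G. Schmid, J. Suomela. A lower bound for distributed vertex coloring. arXiv:2612.21181.
- [BBN25] Y. Bourreau, S. Brandt, A. Nolin. Faster distributed Δ-coloring via a reduction to MIS. arXiv:2508.01762.
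- [BFH+16] S. Brandt, O. Fischer, J. Hirvonen, B. Keller, T. Lempiäinen, J. Rybicki, J. Suomela, J. Uitto. A lower bound for the distributed Lovász local lemma. STOC 2016.
- [Bro41] R. L. Brooks. On colouring the nodes of a network. Math. Proc. Cambridge Philos. Soc. 37, 1941.
- [EPS15] M. Elkin, S. Pettie, H.-H. Su. (2Δ−1)-edge-coloring is much easier than maximal matching in the distributed setting. SODA 2015.
- [FGH+23] M. Flin, M. Ghaffari, M. M. Halldórsson, F. Kuhn, A. Nolin. Coloring fast with broadcasts. SPAA 2023. arXiv:2304.09844.
- [FGH+24] M. Flin, M. Ghaffari, M. M. Halldórsson, F. Kuhn, A. Nolin. A distributed palette sparsification theorem. SODA 2024. arXiv:2301.06457.
- [FHJM26] M. Flin, M. M. Halldórsson, M. Jakob, Y. Maus. Sublogarithmic distributed vertex coloring with optimal number of colors. arXiv:2603.28637.
- [FHM23] M. Fischer, M. M. Halldórsson, Y. Maus. Fast distributed Brooks' theorem. SODA 2023. arXiv:2211.07606.
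- [FHN24] M. Flin, M. M. Halldórsson, A. Nolin. Decentralized distributed graph coloring: cluster graphs. arXiv:2405.07725.
- [HKNT22] M. M. Halldórsson, F. Kuhn, A. Nolin, T. Tonoyan. Near-optimal distributed degree+1 coloring. STOC 2022.
- [HM24] M. M. Halldórsson, Y. Maus. Distributed Delta-coloring under bandwidth limitations. arXiv:2405.09975.
- [HN23] M. M. Halldórsson, A. Nolin. Superfast coloring in CONGEST via efficient color sampling. Theoret. Comput. Sci., 2023.
- [HNT21] M. M. Halldórsson, A. Nolin, T. Tonoyan. Ultrafast distributed coloring of high degree graphs. arXiv:2105.04700.
- [HNT22] M. M. Halldórsson, A. Nolin, T. Tonoyan. Overcoming congestion in distributed coloring. PODC 2022.
- [KS25] S. Khoury, A. Schild. Breaking barriers for distributed MIS by faster degree reduction. arXiv:2505.15652.
- [Len13] C. Lenzen. Optimal deterministic routing and sorting on the congested clique. PODC 2013.
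- [Lin92] N. Linial. Locality in distributed graph algorithms. SIAM J. Comput. 21, 1992.
- [Mau21] Y. Maus. Distributed graph coloring made easy. SPAA 2021. arXiv:2105.05575.
- [MR14] M. Molloy, B. Reed. Colouring graphs when the number of colours is almost the maximum degree. J. Combin. Theory Ser. B 109, 2014.
- [Nao91] M. Naor. A lower bound on probabilistic algorithms for distributive ring coloring. SIAM J. Discrete Math. 4, 1991.
- [New91] I. Newman. Private vs. common random bits in communication complexity. Inform. Process. Lett. 39, 1991.
- [Sio58] M. Sion. On general minimax theorems. Pacific J. Math. 8, 1958.
- [SW10] J. Schneider, R. Wattenhofer. A new technique for distributed symmetry breaking. PODC 2010.
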